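\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Integrable time-dependent potentials on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A particle on a circle, driven by a potential in the form of a traveling wave, has an integral quadratic in the momentum. A problem going back to Kozlov and Bialy asks whether any other time-periodic potential admits an integral polynomial in the momentum. For degrees three and four the answer is known to be negative.

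We prove that the answer is negative for every degree. Periodicity in time is not needed: it suffices that the force have bounded derivatives. Like the derivation of the Liouville property of a metric from its Ivory property, the proof compares two closed $1$-forms that agree along a caustic.

We also show that the statement fails for smooth integrals. The sum of two sinusoidal waves with different velocities and amplitudes of order $\eps$ becomes integrable in the whole phase space after a real-analytic correction of the potential of order $\eps^2$.
\end{abstract}

\section{Introduction}

\subsection{Potentials, integrals, and caustics}

The Newton equation $\ddot q=-u_q(q,t)$ on the circle $\R/2\pi\Z$ is the simplest mechanical system in which chaotic motion is possible; the forced pendulum is an example. Its Hamiltonian is
$$
H(q,t,p)=\frac{p^2}{2}+u(q,t).
$$
The potential $u$ is a real function on the cylinder $M=(\R/2\pi\Z)\times\R$, whose points we denote by $x=(q,t)$. Potentials and integrals are assumed to be of class $C^\infty$.

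An {\it integral} is a real function $F(q,t,p)$ that is constant on trajectories:
\begin{equation}\label{int}
DF:=F_t+pF_q-u_qF_p=0.
\end{equation}
A {\it polynomial integral} of degree $n\ge1$ is an integral of the form
$$
F=a_0p^n+a_1p^{n-1}+\dots+a_n,\qquad a_0\not\equiv0,
$$
where the $a_j$ are functions on $M$.

A level surface of an integral consists of trajectories. Its projection to $M$ may fold over a curve $q=\xi(t)$. The projected trajectories then touch this curve and turn back. As in the theory of billiards, we call such a curve a {\it caustic}.

\subsection{Traveling waves}

\begin{definition}
A potential is a {\it traveling wave} if $u=U(q-Vt)+w(t)$ for some constant $V$ and some functions $U$, $w$ of one variable.
\end{definition}

The term $w$ does not affect the motion, and $(p-V)^2/2+U(q-Vt)$ is an integral. Let us look at this example in the moving frame, where $V=0$, and with $w=0$. The two branches of the level $H=c$ give two closed $1$-forms
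\begin{equation}\label{pm}
\eta_\pm=\pm\sqrt{2(c-U(q))}\,dq-c\,dt,
\end{equation}
the differentials of two solutions of the Hamilton--Jacobi equation. They agree along the caustics $U(q)=c$, and their common $dt$-component is, up to sign, the quadratic integral.

Liouville metrics have the same structure. In the account by Glutsyuk, Izmestiev, and Tabachnikov \cite[Sections 4, 5]{GIT} of the theorems of Blaschke and Darboux, the Ivory property of a net produces closed unit $1$-forms $\phi(u)\,du\pm\psi(v)\,dv$. These forms agree on one family of coordinate lines, which are caustics, and their existence forces the metric to be Liouville. Thus traveling waves are to potentials what Liouville metrics are to surfaces, and what ellipses are to billiard tables.

\subsection{Polynomial integrals}

The analog of the polynomial version of Birkhoff's conjecture is the following question. {\it Suppose that $u$ and a polynomial integral $F$ are periodic in $q$ and $t$. Must $u$ be a traveling wave?}

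The study of such integrals goes back to Kozlov \cite{Ko}, and the question is the subject of a series of papers by Bialy and by Bialy and Mironov \cite{Bi09,Bi13,BM13}. It is a global question. Equation \eqref{int} is a quasi-linear system for the coefficients of $F$, known as the dispersionless Lax reduction of the Benney chain, and it has many local solutions for every $n$; see \cite{Ko,PT}.

The question has been answered affirmatively for $n=3$ \cite{BM13,Bi13} and for $n=4$ \cite{Bi09}. The theorem of \cite{Bi13} requires periodicity in $q$ only. These proofs use the formation of shocks along characteristics. For larger $n$ the system changes type and its characteristic fields need not be genuinely nonlinear. To our knowledge, the question has been open for all $n\ge5$.

Our main result answers it for all degrees.

\begin{theorem}\label{main}
For a potential $u$ on $M$, the following are equivalent:\\
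(i) there is a polynomial integral with bounded coefficients;\\
(ii) there is a polynomial integral, and the force $-u_q$ is bounded together with each of its partial derivatives;\\
(iii) there is a polynomial integral of degree at most two;\\
(iv) $u$ is a traveling wave $U(q-Vt)+w(t)$.

If these conditions hold and $U$ is not constant, then every polynomial integral is a polynomial in $(p-V)^2/2+U(q-Vt)$ with constant coefficients.
\end{theorem}

Condition (ii) covers periodic and quasi-periodic forcing, and it puts no restriction on the behavior of the integral in time.

\subsection{One-sided version of the main result}

The characteristic velocities of the system \eqref{int} are the zeros of the polynomial $F_p$. When they are real, half of the time axis is enough and no bounds have to be assumed.

\begin{theorem}\label{half}
Let a potential $u$ and a polynomial integral $F$ be defined for $t>0$. If all zeros of $F_p(x,\cdot)$ are real for every $x$, then $u$ is a traveling wave.
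\end{theorem}

So a spatially periodic solution of this system, other than a traveling wave, either loses smoothness or acquires non-real characteristic velocities in finite time.

\subsection{Smooth integrals}

For plane billiards, a foliation by caustics near the boundary already forces the table to be an ellipse, according to the recent preprint \cite{OA}. One might therefore expect Theorem \ref{main} to hold for integrals that are merely smooth. It does not. The counterexamples are corrections of the two-wave Hamiltonian, a standard model of the transition to chaos \cite{ED}.

Fix real numbers $V_1<V_2$, $\kappa_1,\kappa_2\ne0$, and $\alpha_1,\alpha_2>0$. Let $\varphi_i=\kappa_i(q-V_it)$ be the phases of the two waves, regarded as coordinates on $\T^2=(\R/2\pi\Z)^2$.

\begin{theorem}\label{two}
For every sufficiently small $\eps>0$ there is a real-analytic potential on $\T^2$,
$$
u=\eps(\alpha_1\cos\varphi_1+\alpha_2\cos\varphi_2)+O(\eps^2),
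$$
that has a proper smooth integral $F:\T^2\times\R\to\R$. The critical set of $F$ consists of four periodic orbits, and the transversal Hessian of $F$ is non-degenerate along them.
\end{theorem}

The regular levels of $F$ are unions of invariant tori. If $\kappa_i$ and $\kappa_iV_i$ are integers, then $u$ and $F$ are $2\pi$-periodic in $q$ and $t$. The force contains harmonics with two different phase velocities, so $u$ is not a traveling wave. The closest earlier construction that we know is that of Corsi and Kaloshin \cite{CK}, which concerns geodesic flows and gives integrability in a cone of momenta. In Theorem \ref{two} the integral is defined everywhere, including both resonance zones.

We do not know whether the bounds in Theorem \ref{main} are necessary. Theorem \ref{half} and the cubic case \cite{Bi13} suggest that they are not.

\begin{conjecture}
Every potential on $M$ that has a polynomial integral is a traveling wave.
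\end{conjecture}

\subsection{Plan of the proofs}

The complex roots of $F=c$ give $n$ closed $1$-forms that generalize \eqref{pm}. We compare two of them along a caustic, as in \cite{GIT}. There the comparison gives separation of variables at each point. Here it gives an identity between time averages, which we continue analytically in $c$.

In Section \ref{s:real} we show that caustics are real and exist for all time.

In Section \ref{s:drift} we show that they all have the same mean velocity.

In Section \ref{s:wave} we deduce that the mean energy is an entire function of the momentum, and we prove Theorems \ref{main} and \ref{half}.

In Section \ref{s:two} we prove Theorem \ref{two}. As in \cite[Section 3]{GIT}, we use a net of caustics as a coordinate system.

Several ingredients are known. The critical values of $F$ are the Riemann invariants of \eqref{int}, and the roots of $F=c$ generate its conservation laws; see \cite{Bi09,PT}. The idea that complex Riemann invariants must be constant comes from \cite{Bi09,BM11}, where it is carried out in low degrees by the maximum principle. The equations \eqref{GT} and the form \eqref{Om} of Section \ref{s:two} are due to Gibbons and Tsarev \cite{GT96,GT99}, and their local relation to potentials is discussed in \cite{PT}.

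\section{Caustics are real and exist for all time}\label{s:real}

In Sections \ref{s:real}--\ref{s:wave}, $F$ is a polynomial integral of degree $n$ on $M=(\R/2\pi\Z)\times J$. Here $J=\R$ for Theorem \ref{main}, and $J=(0,\infty)$ for Theorem \ref{half}. We allow $p$ to be complex; the identity \eqref{int} remains valid.

We first normalize $F$. The coefficients of $p^{n+1}$ and $p^n$ in \eqref{int} give $\pa_qa_0=0$ and $\pa_ta_0+\pa_qa_1=0$. Integration over the circle shows that $a_0$ is constant, say $a_0=1$, and that $a_1=a_1(t)$. The next coefficient gives
$$
\pa_ta_1+\pa_q(a_2-nu)=0,
$$
where $a_2=0$ if $n=1$. Hence $a_1$ is constant and $a_2-nu$ depends on $t$ only. In particular, $u_q=0$ if $n=1$.

Let $n\ge2$. Pass to the coordinates $q-Vt$, $p-V$, where $V=-a_1/n$, and add a function of $t$ to $u$. We obtain
\begin{equation}\label{norm}
F=p^n+nu\,p^{n-2}+a_3p^{n-3}+\dots+a_n.
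\end{equation}
These changes preserve the hypotheses of both theorems. {\it Our aim is to prove that $u_t=0$ in this normalization.} For $n=2$ this is clear, because $F=2H$ and $DH=u_t$.

Near $p=\infty$ put $k=F^{1/n}=p+u/p+\cdots$. The inverse series is
\begin{equation}\label{series}
P(x,k)=k+\sum_{j\ge1}h_j(x)k^{-j},\qquad h_1=-u.
\end{equation}
If $P(x)$ is any smooth simple root of an equation $F(x,\cdot)=c$, then differentiating $F(x,P(x))=c$ and using \eqref{int} gives
\begin{equation}\label{burg}
P_t+\left(\tfrac12P^2+u\right)_q=0.
\end{equation}

\begin{lemma}\label{crit}
Let $F_p(x_0,p_0)=0$, where $p_0\in\C$. If $x\to x_0$ and $p\to p_0$ so that $F_p(x,p)=0$, then
$$
F(x,p)=F(x_0,p_0)+F_q(x_0,p_0)\bigl(q-q_0-p_0(t-t_0)\bigr)+o(|x-x_0|).
$$
\end{lemma}

\begin{proof}
Let $m$ be the multiplicity of the zero $p_0$ of $F_p(x_0,\cdot)$. Then $|p-p_0|^m=O(|x-x_0|)$, and so
$$
F(x_0,p)-F(x_0,p_0)=O(|p-p_0|^{m+1})=o(|x-x_0|).
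$$
Now expand $F(x,p)-F(x_0,p)$ to first order, and note that $F_t=-p_0F_q$ at $(x_0,p_0)$ by \eqref{int}.
\end{proof}

\begin{lemma}\label{bdd}
The coefficients of $F$ are bounded if the force and each of its derivatives are bounded. They are also bounded under the hypothesis of Theorem \ref{half}.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the algebra of functions on $M$ that are bounded together with each of their derivatives. If $\pa_qh\in\mathcal B$ and the mean of $h$ over the circle does not depend on $t$, then $h\in\mathcal B$. Substituting \eqref{series} into \eqref{burg}, we get
$$
\pa_th_j+\pa_q\Bigl(h_{j+1}+\tfrac12\sum_{i+l=j}h_ih_l\Bigr)=0,\qquad j\ge1.
$$
Thus every $h_j$ has constant mean. If $u_q\in\mathcal B$, induction gives $h_j\in\mathcal B$ for all $j$. The coefficients of $F$ are polynomials in the $h_j$, which proves the first claim.

Now let the critical points $p_1(x)\le\dots\le p_{n-1}(x)$ of $F(x,\cdot)$ be real. By Lemma \ref{crit}, the critical value $r_j(x)=F(x,p_j(x))$ is a $C^1$ function satisfying $\pa_tr_j+p_j\pa_qr_j=0$. Hence $\pa_tr_j=0$ wherever $r_j(\cdot,t)$ has an extremum. The maximum and the minimum of $r_j(\cdot,t)$ are therefore independent of $t$, and the critical values are bounded.

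If the coefficients were unbounded, then suitable rescalings $L^{-n}F(x,Lp)$, with $L\to\infty$, would converge to a polynomial $p^n+b_2p^{n-2}+\dots+b_n\ne p^n$ all of whose critical values vanish. But the zeros of a polynomial with $s$ distinct roots account for only $n-s$ of its $n-1$ critical points. So $s=1$, and the limit is $p^n$, a contradiction.
\end{proof}

{\it Until the end of Section \ref{s:wave} we assume that the coefficients of $F$ are bounded, and that either $J=\R$ or all zeros of $F_p$ are real.} In particular, $u$ and the critical points and critical values of $F(x,\cdot)$ are bounded.

\begin{lemma}\label{ell}
If $F_p(x,p)=0$ and $p\notin\R$, then $F_q(x,p)=0$.
\end{lemma}

\begin{proof}
Only the case $J=\R$ needs proof. Since $F$ is real, we may assume that $\Im p>0$. Fix $\delta>0$ and put $h(y)=\operatorname{sign}(y)\max(|y|-\delta,0)^3$. Then $h^2\le Ch'$ on every bounded interval. Let $\chi(t)$ be a smooth function with compact support.

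Denote by $p_j(x)$ the zeros of $F_p(x,\cdot)$ in the upper half-plane, listed with multiplicity, and set $y_j=\Im F(x,p_j)$, $A_j=F_q(x,p_j)$. We claim that
\begin{equation}\label{cacc}
\int_M\chi^2\sum_jh'(y_j)\,|A_j|^2\,\Im p_j\;dq\,dt
=2\int_M\chi\chi'\sum_jh(y_j)\Re A_j\;dq\,dt.
\end{equation}

To see this, take a small regular value $\zeta$ of the map $F_p:M\times\C\to\C$. Put
$$
G=F-\zeta p,\qquad Y=\{(x,p): F_p=\zeta,\ \Im p>0\}.
$$
The surface $Y$ is oriented as a level set of a map to $\C$. Since $F_p$ is holomorphic in $p$, the projection $Y\to M$ preserves orientation at its regular points. On $Y$ one has $dG=F_q\,dq+F_t\,dt$ and $|\Im G|\le C(\Im p+|\zeta|)$. So for small $\zeta$ the form $\chi^2h(\Im G)\,d\Re G$ has compact support in $Y$, and the integral of its differential over $Y$ vanishes.

This differential is a function times $dq\wedge dt$. Its integral is therefore the integral over $M$ of a sum over the roots of $F_p=\zeta$. Let $\zeta\to0$. The roots vary continuously, $dG$ becomes $A_j(dq-p_j\,dt)$, and $d\Im G\wedge d\Re G$ becomes $|A_j|^2\Im p_j\;dq\wedge dt$. This gives \eqref{cacc}.

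Wherever $h(y_j)\ne0$, the number $\Im p_j$ is bounded below by a positive constant. Denote the left side of \eqref{cacc} by $I$. The Cauchy--Schwarz inequality gives $I\le CI^{1/2}(\int\chi'^2dt)^{1/2}$, with $C$ independent of $\chi$. We can take $\chi=1$ on any given interval and make $\int\chi'^2dt$ arbitrarily small. Hence the continuous non-negative function $\sum_j h'(y_j)|A_j|^2\Im p_j$ vanishes. As $\delta$ is arbitrary, the lemma holds for critical points with non-real critical values.

Finally, suppose that $p_0\notin\R$ is a critical point of $F(x_0,\cdot)$ with real critical value, and that $F_q(x_0,p_0)\ne0$. The linear part in Lemma \ref{crit} maps $\R^2$ onto $\C$. So there are nearby critical points with non-real critical values and with $F_q\ne0$, which we have just excluded.
\end{proof}

\begin{lemma}\label{E}
The set $E$ of non-real critical values of $F(x,\cdot)$ does not depend on $x$.
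\end{lemma}

\begin{proof}
Along a smooth path in $M$, label the critical points continuously. While a critical value is non-real, so is its critical point, and the derivative of the critical value vanishes by Lemmas \ref{crit} and \ref{ell}. Such a value is therefore constant along the whole path.
\end{proof}

Call $c\in\R$ {\it regular} if $F\ne c$ at all points of $M\times\C$ where $F_p=F_q=0$. At these points $F_t=0$ as well. By Sard's theorem applied to $\Re F$, the regular values are dense in $\R$.

\begin{lemma}\label{fold}
Let $c$ be regular. Then every multiple root of $F(x,\cdot)=c$ is real and double. The pairs $(x,p)$ with $p$ a multiple root form finitely many curves
$$
q=\xi(t),\quad p=\xi'(t),\qquad t\in J,
$$
with $\xi'$ bounded. If a continuous root $P:M\to\C$ of $F=c$ meets one of these curves, then $P(\xi(t),t)=\xi'(t)$ for all $t\in J$.
\end{lemma}

\begin{proof}
At a multiple root $(x_0,p_0)$ we have $F_q\ne0$, so $p_0$ is real by Lemma \ref{ell}. Suppose that $F_p(x_0,\cdot)$ vanishes at $p_0$ to order $m\ge2$. Differentiating \eqref{int} in $p$ gives $F_{pt}+p_0F_{pq}=-F_q\ne0$ at this point. Hence
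$$
F_p\bigl(q_0+p_0s,\ t_0+s,\ p_0+|s|^{1/m}z\bigr)=|s|\bigl(az^m+b\operatorname{sign}s+o(1)\bigr),\qquad s\to0,
$$
locally uniformly in $z\in\C$, with real $a,b\ne0$. For a suitable sign of $s$ this produces non-real zeros of $F_p$ at which $F_q\ne0$, contrary to Lemma \ref{ell}.

Thus $F_qF_{pp}\ne0$ on the set $\{F=c,\ F_p=0\}$, and this set is locally a graph over the $t$-axis. It is closed and $p$ is bounded on it, so it is a finite covering of $J$. Differentiating $F=c$ along a component gives $\xi'=-F_t/F_q=p$.

Along such a curve the double root never meets the other roots. So the set of $t$ at which $P$ equals the double root is open and closed.
\end{proof}

From now on, the word caustic refers to the curves $q=\xi(t)$ of Lemma \ref{fold}, with $\xi$ lifted to a real-valued function.

\section{Caustics do not drift}\label{s:drift}

For $c\notin\R\cup E$, the roots of $F(x,\cdot)=c$ are simple for all $x$, and they form an $n$-fold covering of $M$. For large $|c|$ this covering is trivial, since the roots are given by \eqref{series} with $k^n=c$. Each half-plane remains connected when $E$ is removed, so the covering is trivial for all $c\notin\R\cup E$.

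We call the resulting $n$ functions $P:M\to\C$ the {\it sheets} over $c$. They depend holomorphically on $c$ and can be continued along any path in $\C\setminus(\R\cup E)$. For large $k$ one has, uniformly on $M$,
\begin{equation}\label{asym}
P=k+O(1/k),\qquad H(x,P)=\tfrac12k^2+O(1/k).
\end{equation}

Choose strips $\Pi_\pm=\{0<\pm\Im c<\delta_0\}$ disjoint from $E$. Over $\Pi_\pm$ the sheets form $n$ holomorphic families $P^\pm_a(x,c)$, $a=1,\dots,n$, and
\begin{equation}\label{hold}
|P^\pm_a(x,c)-P^\pm_a(x,c')|\le2n\,|c-c'|^{1/n}.
\end{equation}
Indeed, $F$ is monic, so a root over any point of the segment $[c,c']$ lies within distance $|c-c'|^{1/n}$ of one of the $n$ roots over $c$. By \eqref{hold}, these families extend continuously to real $c$, uniformly in $x$. We call the limits the {\it upper} and {\it lower sheets} over $c\in\R$. At each $x$ the upper sheets list the roots with their multiplicities, and so do the lower ones.

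To a sheet $P$ we assign the $1$-form
$$
\eta_P=P\,dq-H(x,P)\,dt.
$$
It is closed by \eqref{burg}; for real $c$ it is a uniform limit of closed forms. Define the {\it mean momentum} and the {\it mean energy} of $P$ by
$$
\mu(P)=\frac1{2\pi}\int_0^{2\pi}P\,dq,\qquad
e(P)=\lim_{m\to\infty}\frac1{T_m}\int_1^{T_m}H\bigl(0,t,P(0,t)\bigr)\,dt.
$$
The first does not depend on $t$. In the second, $T_m\to+\infty$ is a sequence, fixed once and for all, along which the limit exists for all sheets. For non-real $c$ such a sequence is provided by Montel's theorem, since the averages are holomorphic in $c$ and uniformly bounded when $c$ is bounded. By \eqref{hold}, the same sequence serves for real $c$. Both $\mu$ and $e$ are holomorphic in $c$ and continuous up to the real axis.

\begin{lemma}\label{act}
Let $q=\xi(t)$ be a smooth curve and $P$ a sheet. The integral of $\eta_P$ over the part $1\le t\le T_m$ of the curve equals
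$$
\mu(P)\,\xi(T_m)-e(P)\,T_m+o(T_m).
$$
\end{lemma}

\begin{proof}
A primitive $S$ of $\eta_P$ on $\R\times J$ has bounded derivative in $q$, and $S(q+2\pi,t)=S(q,t)+2\pi\mu(P)$. Hence $S(q,t)=S(0,t)+\mu(P)q+O(1)$. By the definition of $e$, one has $S(0,T_m)=-e(P)T_m+o(T_m)$.
\end{proof}

\begin{lemma}\label{cross}
Let $a\ne b$ and $x\in M$. Then $P^+_a(x,c)=P^+_b(x,c)$ for at most one real $c$.
\end{lemma}

\begin{proof}
Suppose that equality holds for two values, and join them by a circular arc $\gamma$ through $\Pi_+$. The arcs $P_a^+(x,\gamma)$ and $P_b^+(x,\gamma)$ are simple and have only their endpoints in common, so they bound a Jordan domain. The polynomial $F(x,\cdot)$ maps this domain onto a bounded open set whose boundary lies in $\gamma$. This is impossible, because $\C\setminus\gamma$ is connected.
\end{proof}

We can now find the mean velocity of a caustic.

\begin{lemma}\label{drift}
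Every caustic satisfies $\xi(T_m)/T_m\to0$.
\end{lemma}

\begin{proof}
Let the caustic belong to the regular value $c_0$, and let $v$ be a limit point of the bounded sequence $\xi(T_m)/T_m$. Take a point $x_0$ of the caustic, with double root $p_0$. Exactly two upper sheets, say $P_a^+(\cdot,c_0)$ and $P_b^+(\cdot,c_0)$, take the value $p_0$ at $x_0$.

Since $F_qF_{pp}\ne0$ at $(x_0,p_0)$, for every real $c$ close to $c_0$ the equation $F=c$ has a double root near $p_0$ over some point near $x_0$. By continuity, $P_a^+(\cdot,c)$ and $P_b^+(\cdot,c)$ both pass through this root. If $c$ is regular, Lemma \ref{fold} shows that these two sheets, and hence their $1$-forms, agree along a whole caustic $\xi_c$.

By Lemma \ref{cross}, for $c\ne c_0$ the curves $\xi_c$ and $\xi$ are disjoint on the cylinder. Hence $\xi_c-\xi$ is bounded. Integrate the two forms along $\xi_c$ and apply Lemma \ref{act}. We obtain
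\begin{equation}\label{mirror}
e(P^+_a)-v\mu(P^+_a)=e(P^+_b)-v\mu(P^+_b)
\end{equation}
for all regular $c$ near $c_0$, and by continuity for all real $c$ near $c_0$. By the reflection principle, \eqref{mirror} holds throughout $\Pi_+$.

Continue this identity along a path in the upper half-plane, avoiding $E$, to large values of $c$. The two sheets remain distinct. They become $P(x,k)$ and $P(x,\omega k)$, where $\omega^n=1$ and $\omega\ne1$. By \eqref{asym}, the identity reads
$$
\tfrac12k^2-vk=\tfrac12\omega^2k^2-v\omega k+O(1/k).
$$
Therefore $\omega=-1$ and $v=0$.
\end{proof}

\section{No drift implies traveling wave}\label{s:wave}

\begin{lemma}\label{glue}
Let $P$ be an upper sheet and $P'$ a lower sheet over the same regular value. If they agree at one point of $M$, then $e(P)=e(P')$.
\end{lemma}

\begin{proof}
We may assume that $P\not\equiv P'$. Then the closed set $\{P=P'\}$ has a boundary point, and the common value there is a multiple root. By Lemma \ref{fold}, the forms $\eta_P$ and $\eta_{P'}$ agree along a caustic. Now apply Lemmas \ref{act} and \ref{drift}.
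\end{proof}

\begin{lemma}\label{ent}
If $P$ is a sheet over $c\notin\R\cup E$, then $H(x,P(x))=e(P)$ for all $x\in M$.
\end{lemma}

\begin{proof}
Fix $x$. If $F(x,p)\notin\R\cup E$, there is exactly one sheet $P$ with $P(x)=p$, and we put $\Phi(p)=e(P)$. The function $\Phi$ is holomorphic, and it is bounded on bounded sets. We show that it extends to an entire function.

Suppose that $c_0=F(x,p_0)$ is real and $F_p(x,p_0)\ne0$. Use $c=F(x,p)$ as a coordinate near $p_0$. There are indices $a,b$ such that $\Phi=e(P_a^+)$ for $\Im c>0$ and $\Phi=e(P_b^-)$ for $\Im c<0$. For real $c$ near $c_0$, the sheets $P_a^+(\cdot,c)$ and $P_b^-(\cdot,c)$ agree at $x$. By Lemma \ref{glue}, the two boundary values of $\Phi$ coincide for regular $c$, and hence for all real $c$ near $c_0$. By Morera's theorem, $\Phi$ is holomorphic near $p_0$.

Only finitely many points remain, namely the critical points of $F(x,\cdot)$ and the preimages of $E$. They are removable singularities.

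By \eqref{asym}, the entire function $\Phi(p)-H(x,p)$ tends to zero at infinity. So it vanishes identically.
\end{proof}

\noindent\textbf{Proof of Theorems \ref{main} and \ref{half}.}
Take a sheet $P$ over a non-real value. By Lemma \ref{ent}, the function $P^2/2+u$ is constant on $M$. By \eqref{burg}, $P_t=0$, and therefore $u_t=0$. Undoing the normalization \eqref{norm}, we see that $u$ is a traveling wave. This proves (i)$\Rightarrow$(iv) and, in view of Lemma \ref{bdd}, Theorem \ref{half}.

The implication (ii)$\Rightarrow$(i) is contained in Lemma \ref{bdd}, and (iii)$\Rightarrow$(iv) was noted at the beginning of Section \ref{s:real}. Clearly (iv) implies (ii) and (iii).

It remains to describe the integrals of a traveling wave with non-constant $U$. Any polynomial integral $F$ has degree at least two and, by Lemma \ref{bdd}, bounded coefficients. So the argument above applies to it. In the normalization \eqref{norm}, $u$ does not depend on $t$, so the frame moves with the wave. The sheets do not depend on $t$ either, and hence neither does $F=c+\prod_a(p-P_a)$.

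The even and odd parts of $F$ in $p$ are then integrals. The odd part vanishes on the trajectories that cross the line $p=0$. These fill an open set, so the odd part is zero. The even part can be written as $\sum b_j(q)H^j$, and \eqref{int} gives $b_j'=0$. \qed

\section{Smooth integrability does not imply traveling wave}\label{s:two}

By Lemma \ref{drift}, a polynomial integral does not allow two families of caustics with different mean velocities. To prove Theorem \ref{two} we construct two such families. They will be the coordinate lines $\theta_i=\mathrm{const}$ on a torus, and $v_i$ will be the velocity $dq/dt$ along the $i$-th family.

Write $\pa_i=\pa/\pa\theta_i$. We regard $u,v_1,v_2,t$ as unknown functions of $\theta=(\theta_1,\theta_2)$. The first three will satisfy the Gibbons--Tsarev system
\begin{equation}\label{GT}
\pa_1\pa_2u=\frac{2\,\pa_1u\,\pa_2u}{(v_1-v_2)^2},\qquad
\pa_2v_1=\frac{\pa_2u}{v_2-v_1},\qquad
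\pa_1v_2=\frac{\pa_1u}{v_1-v_2},
\end{equation}
and $q$ will be a primitive of the form
\begin{equation}\label{dq}
v_2\,\pa_1t\,d\theta_1+v_1\,\pa_2t\,d\theta_2.
\end{equation}
Put $\tau_1=1/(\kappa_1(V_2-V_1))$ and $\tau_2=1/(\kappa_2(V_1-V_2))$, so that $t=\tau_1\varphi_1+\tau_2\varphi_2$.

\begin{lemma}\label{net}
For small $\eps$ there are real functions $u,v_1,v_2,s$ of $\theta\in\T^2$, holomorphic for $|\Im\theta_i|<4$, with the following properties.\\
(a) The functions $u,v_1,v_2$ are even in each variable and satisfy \eqref{GT}.\\
(b) For $t=\tau_1\theta_1+\tau_2\theta_2+s$, the form \eqref{dq} is closed, and its periods along the two coordinate circles are $2\pi V_2\tau_1$ and $2\pi V_1\tau_2$.\\
(c) Uniformly for $|\Im\theta_i|<4$,
$$
u=\eps(\alpha_1\cos\theta_1+\alpha_2\cos\theta_2)+O(\eps^2),\qquad v_i=V_i+O(\eps),\qquad s=O(\eps).
$$
\end{lemma}

\begin{proof}
For $a,b\in\{0,1\}$, let $B_{ab}$ be the Banach algebra of real functions on $\T^2$ with the norm
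$$
\sum_{m\in\Z^2}|\hat f(m)|\,(1+|m_1|)^a(1+|m_2|)^b\,e^{4|m_1|+4|m_2|}.
$$
Let $\langle f\rangle_i$ be the mean of $f$ with respect to $\theta_i$. Let $Nf$ be the part of the Fourier series of $f$ with $m_1m_2\ne0$. We look for
$$
u=\eps(\alpha_1\cos\theta_1+\alpha_2\cos\theta_2)+w,\qquad v_i=V_i+z_i,
$$
where $w,z_1,z_2,s\in B_{11}$. We require that $w,z_1,z_2$ be even in each variable, that $s(-\theta)=-s(\theta)$, and that $Nw=w$, $Ns=s$.

Consider the map that sends $(\eps;w,z_1,z_2,s)$ to the following four components:
\begin{align*}
&\pa_1\pa_2u-\frac{2\,\pa_1u\,\pa_2u}{(v_1-v_2)^2};\\
&\Bigl(\pa_2v_1-\frac{\pa_2u}{v_2-v_1},\ \ \langle v_1\pa_2t\rangle_2-V_1\tau_2\Bigr);\\
&\Bigl(\pa_1v_2-\frac{\pa_1u}{v_1-v_2},\ \ \langle v_2\pa_1t\rangle_1-V_2\tau_1\Bigr);\\
&N\bigl(\pa_2(v_2\pa_1t)-\pa_1(v_1\pa_2t)\bigr).
\end{align*}
The first component lies in $B_{00}$ and is odd in each variable. The second consists of two elements of $B_{10}$. One is even in $\theta_1$ and odd in $\theta_2$. The other is a function of $\theta_1$, which is even because $v_1\pa_2t$ is invariant under $\theta\mapsto-\theta$. The third component has the same description with the variables interchanged. The fourth lies in $NB_{00}$ and changes sign under $\theta\mapsto-\theta$.

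As a map into the product of these closed subspaces, our map is analytic near the origin and vanishes there. Its derivative at the origin with respect to $(w,z_1,z_2,s)$ has the components
\begin{gather*}
\pa_1\pa_2w;\qquad
\Bigl(\pa_2z_1-\frac{\pa_2w}{V_2-V_1},\ \tau_2\langle z_1\rangle_2\Bigr);\qquad
\Bigl(\pa_1z_2-\frac{\pa_1w}{V_1-V_2},\ \tau_1\langle z_2\rangle_1\Bigr);\\
(V_2-V_1)\,\pa_1\pa_2s+N(\tau_1\pa_2z_2-\tau_2\pa_1z_1).
\end{gather*}
This operator is triangular. One recovers $w$, then $z_1,z_2$, then $s$, by dividing Fourier coefficients by $m_1$, $m_2$, or $m_1m_2$, and these operations are bounded in the chosen norms. So the derivative is an isomorphism. The implicit function theorem gives a zero of the map that depends analytically on $\eps$ and vanishes at $\eps=0$. The first equation shows that $w=O(\eps^2)$. This proves (a) and (c).

The functions $\langle v_1\pa_2t\rangle_2$ and $\langle v_2\pa_1t\rangle_1$ are constant. Hence both partial means of $\pa_2(v_2\pa_1t)-\pa_1(v_1\pa_2t)$ vanish, and this expression equals its image under $N$, which is zero. So the form \eqref{dq} is closed. Its periods are given by the same two constants.
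\end{proof}

Let $q$ be the primitive of \eqref{dq} with $q(0)=0$. By (b) and (c), the differences $\kappa_i(q-V_it)-\theta_i$ are periodic and of order $\eps$, together with their derivatives. Thus $\theta\mapsto(\varphi_1,\varphi_2)$ is an analytic diffeomorphism of the torus, and $u$ becomes a potential of the form stated in Theorem \ref{two}.

Along the curves $\theta_i=\mathrm{const}$ one has $dq=v_i\,dt$. It follows that $D\theta_i=(p-v_i)\,\pa_q\theta_i$. Consider the form
\begin{equation}\label{Om}
\Omega=dp+\frac{\pa_1u}{p-v_1}\,d\theta_1+\frac{\pa_2u}{p-v_2}\,d\theta_2.
\end{equation}

\begin{lemma}\label{frob}
The plane field $\Omega=0$ contains the vector field $D$ and is integrable.
\end{lemma}

\begin{proof}
One has $\Omega(D)=-u_q+\sum_i\pa_iu\,\pa_q\theta_i=0$. The plane field is spanned by the fields $X_i=\pa_i+\frac{\pa_iu}{v_i-p}\pa_p$. The last two equations in \eqref{GT} give
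$$
[X_1,X_2]=\frac{v_1-v_2}{(v_1-p)(v_2-p)}\left(\pa_1\pa_2u-\frac{2\,\pa_1u\,\pa_2u}{(v_1-v_2)^2}\right)\pa_p,
$$
and this vanishes by the first equation.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{two}.}
Put $R_i=\cos\theta_i$. Being even, the functions $u,v_1,v_2$ are analytic functions of $R=(R_1,R_2)$. Since $\cosh4>12$, they are defined for $|R_i|\le12$, and the estimates (c) hold there with derivatives. The system \eqref{GT} and the form \eqref{Om} keep their shape in the variables $R_i$, so the plane field is integrable in this larger domain. Let $Q=[-1,1]^2$. We construct a smooth function on $Q\times\R$ that is constant on the leaves. By Lemma \ref{frob}, its pull-back to $\T^2\times\R$ is an integral.

We start near the resonance $p=V_1$. Put $p=V_1+\sqrt{2\eps\alpha_1}\,y$. For $|R_i|\le12$ and $|y|\le3$, the form
$$
\Omega_1=\frac{p-v_1}{\eps\alpha_1}\,\Omega=dR_1+2y\,dy+O(\sqrt\eps)
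$$
is analytic and integrable, and the estimate holds with derivatives. So the leaf through any point of the box $Q\times\{|y|\le3\}$ is the graph of a function $R_1(R_2,y)$ over the rectangle $|R_2|\le1$, $|y|\le3$. It is close to a level surface of $R_1+y^2$. Let $G_1$ be the value of $R_1$ on this leaf at $R_2=y=0$. Then $G_1$ is a smooth function on the box, constant on the leaves, and
$$
G_1=R_1+y^2+O(\sqrt\eps)\quad\text{in }C^2.
$$
Each level $G_1=g$ with $3\le g\le4$ consists of two graphs over $Q$. Define $\Omega_2$ and $G_2$ near $p=V_2$ in the same way.

Remove from $Q\times\R$ the two sets $\{G_i<3\}$. What remains is three slabs, bounded by leaves that are graphs over $Q$. In the slabs the coefficients of $\Omega$ are smooth and bounded, so every leaf there is a graph over $Q$. Let $\lambda$ be the value of $p$ on a leaf at $R=0$. This is a smooth function with $\pa_p\lambda>0$. On each component of $\{3\le G_i\le4\}$, the function $G_i$ is a function of $\lambda$ with non-zero derivative.

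Set $F=10-G_1$ on $\{G_1\le4\}$ and $F=G_2-10$ on $\{G_2\le4\}$. Extend $F$ to the slabs as a smooth function of $\lambda$, with negative derivative in the middle slab and positive derivative in the two outer ones, and with $F=\lambda$ for large $|\lambda|$. The result is a proper smooth integral on $\T^2\times\R$.

This integral has no critical points in the slabs. On $\{G_i<3\}$, the form $dF$ is a non-zero multiple of $\Omega_i$. The pull-back of $\Omega_i$ to $\T^2\times\R$ vanishes exactly when $p=v_i$ and $\sin\theta_i=0$. These conditions define four circles. They are orbits, because the critical set of an integral is invariant. The transversal Hessian is non-degenerate, because $G_i$ is $C^2$-close to $\cos\theta_i+y^2$. \qed

\begin{remark}
For the waves $\cos(q\mp t)$, expanding the solution in Lemma \ref{net} to second order gives
$$
u=\eps\bigl(\cos(q-t)+\cos(q+t)\bigr)+\frac{\eps^2}2\cos2q-\frac{\eps^2}4\bigl(\sin^2(q-t)+\sin^2(q+t)\bigr)+O(\eps^3).
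$$
In classical perturbation theory, the two waves produce at $p=0$ the resonant term $-\frac12\eps^2\cos2q$, which opens a new chain of islands. The correction cancels exactly this term.
\end{remark}

\end{document}
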